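\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\calC}{\mathcal C}
\DontPrintSemicolon

\title{A Deterministic Constant-Factor Approximation for the Restricted
Submodular Santa Claus Problem under a Budget}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Santa Claus problem asks for an allocation of indivisible items that
maximizes the smallest value received by a player. Its restricted assignment
case has long admitted constant-factor approximations for additive values. On
instances with $N$ players and items, however, the best previous factor is
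$O(\log\log N)$ for submodular values~\cite{BGR}, and $O(\log N)$ for additive
values when assignments have costs and a budget must be respected~\cite{RRW}.
We obtain a constant factor for both problems at once. Our algorithm is
deterministic, runs in polynomial time with value oracles, never exceeds the
budget, and is a $1000$-approximation for monotone submodular valuations.
Without monotonicity it is a $3000$-approximation.

The algorithm rounds a configuration LP one binary digit at a time. Its central
component is a splitting oracle that writes the current solution as an explicit
mixture of two coarser solutions. The mixture preserves the cost exactly, and
each of its two outcomes inherits a bound on a symmetric measure of overlap
between bundles. This bound replaces the congestion of individual items and
does not depend on the bundle sizes.
\end{abstract}

\section{Introduction}

Max-min fair allocation, also called the Santa Claus problem, is a basic
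question in scheduling and fair division. Items are distributed among players
so that the least satisfied player is as well off as possible. Even for
additive valuations, the configuration LP has a polynomial integrality
gap~\cite{BS}. Much of the literature therefore concerns the \emph{restricted
assignment} case, in which an item has the same value for every player who is
allowed to receive it. Any factor below $2$ remains NP-hard in this
case~\cite{BD}.

For additive values, Bansal and Sviridenko~\cite{BS} obtained an
$O(\log\log N/\log\log\log N)$-approximation, where $N$ counts players and
items. Feige~\cite{Feige} proved that the integrality gap is constant by
repeated use of the Lov\'asz local lemma, and Haeupler, Saha, and
Srinivasan~\cite{HSS} made his proof constructive. Asadpour, Feige, and
Saberi~\cite{AFS} introduced a local search for hypergraph matchings. Later
work made it efficient~\cite{AKS} and reached the factor
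$4+\varepsilon$~\cite{CM,DRZ}.

Submodular valuations are less well understood. Goemans et al.~\cite{GHIM}
gave an early polynomial factor for the general problem, and Bamas, Morell, and
Rohwedder~\cite{BMR} improved it to $N^\varepsilon$. Chekuri et al.~\cite{CKMV}
obtained strong guarantees when all items are small, and Chen et
al.~\cite{CFHLZ} recently studied subadditive valuations. For restricted
assignment, Bamas, Garg, and Rohwedder~\cite{BGR} gave a randomized
$O(\log\log N)$-approximation and left a constant factor open. The obstacle is
that the marginal value of an item depends on its bundle. One player may need a
few hundred items while another needs millions of the same items, so the
hypergraph to be matched is far from uniform.

Assignment costs create a second obstacle. Rohwedder, Rouhani, and
Wennmann~\cite{RRW} introduced the \emph{budgeted} problem, in which giving an
item to a player has a cost and the total cost is bounded. For additive values
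they obtained a randomized $O(\log N)$-approximation through cost-preserving
dependent rounding. To our knowledge, these are the best previous guarantees
for the two problems.

\begin{table}[t]
\centering\small
\caption{Polynomial-time guarantees in the restricted assignment case.}
\label{tab:results}
\begin{tabular}{llccl}
\hline
Reference & Valuations & Budget & Factor & Main approach\\
\hline
\cite{Feige,HSS} & additive & no & $O(1)$ & iterated local lemma\\
\cite{CM,DRZ} & additive & no & $4+\varepsilon$ & local search\\
\cite{RRW} & additive & yes & $O(\log N)$ & dependent rounding\\
\cite{BGR} & monotone submodular & no & $O(\log\log N)$ & sampling, local lemma\\
Theorem~\ref{thm:main} & monotone submodular & yes & $1000$ & two-point splitting\\
Theorem~\ref{thm:main} & submodular & yes & $3000$ & two-point splitting\\
\hline
\end{tabular}
\end{table}

We treat a common generalization. There are $n$ players and $m$ items, and
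$N=n+m$. Player $i$ has a set $\Gamma_i$ of permitted items and a non-negative
submodular function $f_i$ on the subsets of $\Gamma_i$, with
$f_i(\varnothing)=0$, given by a value oracle. The instance is
\emph{restricted}: there are numbers $p_j$ such that
\begin{equation}
  f_i(\{j\})=p_j\qquad\text{whenever }j\in\Gamma_i .
  \label{eq:restricted}
\end{equation}
This includes the model of~\cite{BGR}, where all players share one function.
We are also given costs $c_{ij}\ge0$ and a budget $B\ge0$. An allocation
consists of disjoint sets $S_i\subseteq\Gamma_i$, and items may remain
unassigned. It is \emph{feasible} if $\sum_i\sum_{j\in S_i}c_{ij}\le B$. Let
$\OPT$ be the maximum of $\min_i f_i(S_i)$ over feasible allocations.

\medskip
\noindent\textit{Does the restricted Santa Claus problem keep its
constant-factor approximability under submodular valuations and under a budget?}

\paragraph{Our contribution.}
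It does, even when both features are present. Table~\ref{tab:results} places
the result among earlier ones.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a restricted
instance with monotone submodular valuations, returns a feasible allocation in
which every player has value at least $\OPT/1000$. For valuations that need not
be monotone, the guarantee is $\OPT/3000$.
\end{theorem}

Our treatment of the budget echoes an idea of Chen, Lin, Sun, and Zhang~\cite{CLSZ} from
deterministic submodular maximization over a matroid. Each step of their
algorithm must meet a numerical target and must also supply a certificate for a
recursive call. Their oracle achieves both by returning an explicit mixture of
at most two outcomes. We build an oracle of the same form for rounding. Here the
numerical target is the cost, and the certificate bounds the overlap among the
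bundles that are still in use. The two outcomes are constructed differently.
In~\cite{CLSZ} they come from a multiplier search, and the certificate holds on
average. Ours come from a sign vector and its negative. Each satisfies the
certificate, so the recursion can continue with the cheaper one.

The main new ingredient is the certificate. Give the items of each bundle $C$
weights $w_C(j)$ that are proportional to their marginal values and sum to one.
We measure the overlap of two bundles by
\[
  \kappa(C,D)=\sum_j\min\{w_C(j),w_D(j)\}.
\]
The LP bounds the weighted row sums of this matrix. By symmetry, the same bound
controls its column sums, whatever the bundle sizes are. Matrices with bounded
row and column sums have discrepancy independent of their dimensions, as shown
by Harvey~\cite{Harvey}. Consequently, all rounding steps together lose only a
constant. At the end, a bounded overlap is enough to share the items, provided
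that each item favors the bundles in which it has larger weight.

The remaining tools are classical. The distinction between fat and thin items
is from~\cite{BS}, and the use of marginal values as bundle-dependent weights
appears in~\cite{BGR}. Rounding digit by digit goes back to Lov\'asz, Spencer,
and Vesztergombi~\cite{LSV}, and splitting along trails to Gabow~\cite{Gabow}.
Feige~\cite{Feige} also reduces the LP support by repeated applications of the
local lemma.

\paragraph{Organization.}
Section~\ref{sec:prelim} introduces the LP and the parameters.
Section~\ref{sec:alg} describes and analyzes the subroutines.
Section~\ref{sec:analysis} derives Theorem~\ref{thm:main} and bounds the running
time, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and valuations}

All numerical data and oracle answers are rational, and running times are
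polynomial in their encoding length. For a vector $a$ and a set $S$, write
$a(S)=\sum_{j\in S}a_j$. For a set function $f$, write
$f(j\mid S)=f(S\cup\{j\})-f(S)$. Submodularity means that
$f(j\mid S)\ge f(j\mid S')$ whenever $S\subseteq S'$ and $j\notin S'$. We use
two standard consequences, neither of which needs monotonicity. First,
\begin{equation}
  f(O\cup S)\le f(S)+\sum_{j\in O\setminus S}f(j\mid S).
  \label{eq:upper}
\end{equation}
Second, suppose that $f(\varnothing)=0$, that $S$ is built one item at a time,
and that $\omega_j$ is the marginal value of $j$ when it is inserted. Then
\begin{equation}
  \omega(S)=f(S),\qquad f(S')\ge\omega(S')\quad\text{for all }S'\subseteq S.
  \label{eq:lower}
\end{equation}

\subsection{Columns and the linear program}

Suppose that the items are divided into \emph{fat} and \emph{thin} items. A
\emph{column} $C$ consists of a player $i$, a nonempty set
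$S_C\subseteq\Gamma_i$ of thin items, and positive weights $\omega_C(j)$ for
$j\in S_C$. Its cost is $c_C=\sum_{j\in S_C}c_{ij}$. Its normalized weights are
$w_C(j)=\omega_C(j)/\omega_C(S_C)$ on $S_C$ and zero elsewhere. The overlap
$\kappa$ defined in the introduction is symmetric and takes values in $[0,1]$.

Let $\calC$ be a finite set of columns, and let $\calC_i$ contain those of
player $i$. The following system has a variable $x_{ij}\ge0$ for each fat
$j\in\Gamma_i$ and a variable $z_C\ge0$ for each $C\in\calC$:
\begin{equation}
\begin{aligned}
  \sum_jx_{ij}+\sum_{C\in\calC_i}z_C&=1&&\text{for every player }i,\\
  \sum_ix_{ij}&\le1&&\text{for every fat item }j,\\
  \sum_{C:\,j\in S_C}z_C&\le1&&\text{for every thin item }j,\\
  \cost(x,z):=\sum_{i,j}c_{ij}x_{ij}+\sum_Cc_Cz_C&\le B.
\end{aligned}
\tag{P}\label{eq:P}
\end{equation}

\subsection{The deterministic local lemma}

We use the following special case of the general deterministic local lemma of
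Chandrasekaran, Goyal, and Haeupler, with their slack parameter set to $1/4$.

\begin{theorem}[Chandrasekaran, Goyal, and Haeupler~\cite{CGH}]\label{thm:lll}
Let $\mathcal E$ be a finite family of events, each determined by a specified
subset of $q$ independent uniform signs. Write $E'\sim E$ if $E'\ne E$ and the
two subsets intersect. Suppose that numbers $\xi(E)\in(0,1/2]$ satisfy
\[
  \Pr[E]\le\Bigl(\xi(E)\prod_{E'\sim E}(1-\xi(E'))\Bigr)^{5/4}
  \qquad\text{for all }E\in\mathcal E.
\]
Suppose also that the probability of each event, conditioned on any partial
assignment of the signs, can be computed in polynomial time. Then an assignment
avoiding all the events can be found deterministically in polynomial time.
\end{theorem}

\subsection{Parameters}

Let $\ell=1$ for monotone valuations and $\ell=2$ in general. Set
\begin{equation}
  \alpha=\ell\bigl(498(\ell+1)+1\bigr),\qquad
  \tau=\frac1\alpha,\qquad \theta=498\tau .
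  \label{eq:parameters}
\end{equation}
Thus $\alpha=997$ or $\alpha=2990$, and
\begin{equation}
  \frac1\ell-\ell\theta=\theta+\tau,\qquad \frac{\theta}{249}-\tau=\tau .
  \label{eq:identities}
\end{equation}
Given a guess $T$ for the optimum, we divide all valuations by $T$. After this
scaling, item $j$ is fat if $p_j\ge\tau$ and thin otherwise. A column $C$ of
player $i$ is \emph{valid} if
\[
  \omega_C(S_C)\ge\theta\qquad\text{and}\qquad
  f_i(S)\ge\omega_C(S)\quad\text{for all }S\subseteq S_C.
\]
In a valid column, $\omega_C(j)\le p_j<\tau$ for every $j\in S_C$. Ties that are
not otherwise specified are resolved by a fixed order.

\section{Algorithm}\label{sec:alg}

\subsection{Overview}

For a correct guess, each player in an optimal allocation has either a fat item
or a valuable set of thin items. We first solve \eqref{eq:P} over polynomially
many valid columns. The valuations play no further role, because the column
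weights are additive lower bounds on them.

Next we make all coordinates multiples of $2^{-K}$ and remove one binary digit
at a time. The player constraints, the fat-item constraints, and the budget
hold exactly throughout. The thin-item constraints are dropped, and we maintain
a bound on the total overlap of every surviving column instead. When the
solution becomes integral, each player holds one fat item or one column. The
selected columns may still intersect. The overlap bound lets each of them keep
a constant fraction of its weight.

\subsection{Main procedure}

Algorithm~\ref{alg:main} tries every guess in
\[
  \mathcal T=\{1.003^t\,p_j:\ p_j>0,\ t\in\mathbb Z_{\ge0},\ 1.003^t\le m\}.
\]
Its two subroutines are specified in Lemma~\ref{lem:lp} and
Algorithm~\ref{alg:round}.

\begin{algorithm}[ht]
\KwIn{A restricted instance with costs and a budget.}
\KwOut{A feasible allocation.}
Record the empty allocation as a candidate\;
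\ForEach{$T\in\mathcal T$}{
  Scale the original valuations by $1/T$ and classify the items\;
  \If{Lemma~\ref{lem:lp} produces valid columns $\calC$ and a solution $(x,z)$
  of \eqref{eq:P}}{
    Record $\operatorname{Round}(\calC,x,z)$ as a candidate\;
  }
}
\Return{a candidate whose minimum unscaled value is largest}\;
\caption{Main algorithm}\label{alg:main}
\end{algorithm}

\subsection{Column search}

To solve the LP, we need to find a cheap valid column under given item prices.
The search fills $\ell$ disjoint blocks in order of increasing price per unit of
value. For $\ell=2$ this is a version of Twin Greedy~\cite{HCCW}. The last two
states of the search lie on opposite sides of the target $\theta$. The earlier
state bounds the price of every valuable set from below, and the later state
supplies the column.

\begin{algorithm}[ht]
\KwIn{A player $i$ and prices $a_j\ge0$ on the thin items of $\Gamma_i$.}
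\KwOut{A valid column of player $i$, or failure.}
$U_1,\ldots,U_\ell\gets\varnothing$\;
\While{some thin $j\in\Gamma_i\setminus\bigcup_bU_b$ and some $b$ have
$f_i(j\mid U_b)>0$}{
  Choose such a pair minimizing $a_j/f_i(j\mid U_b)$, preferring the largest
  marginal value in a tie\;
  $\omega_j\gets f_i(j\mid U_b)$ and $U_b\gets U_b\cup\{j\}$\;
  \lIf{$f_i(U_b)\ge\theta$}{\Return{the column with set $U_b$ and weights $\omega$}}
}
\Return{failure}\;
\caption{Column search}\label{alg:column}
\end{algorithm}

\begin{lemma}\label{lem:column}
Every column returned by Algorithm~\ref{alg:column} is valid. If a set
$O\subseteq\Gamma_i$ of thin items has $f_i(O)\ge1$, then the algorithm returns
a column $C$ with $a(S_C)\le a(O)$.
\end{lemma}

\begin{proof}
Validity follows from \eqref{eq:lower}. Write $f=f_i$. Let $U_1,\ldots,U_\ell$
be the blocks just before the final insertion, or at termination if the search
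fails. Each has value below $\theta$. We have
\[
  1\le f(O)\le\sum_{b=1}^{\ell}f(O\cup U_b).
\]
For $\ell=1$ this is monotonicity. For $\ell=2$, the sets $O\cup U_1$ and
$O\cup U_2$ intersect in $O$, so it follows from submodularity and
non-negativity.

An item is always inserted into a block where its marginal value is largest.
The tie rule ensures this also for items of price zero. Hence
$f(j\mid U_b)\le\omega_j$ whenever $j$ belongs to a block other than $U_b$. Put
\[
  G=\sum_{j\in O\setminus\bigcup_bU_b}\max\Bigl\{0,\max_bf(j\mid U_b)\Bigr\}.
\]
By \eqref{eq:upper} and \eqref{eq:lower},
$f(O\cup U_b)\le\sum_{b'}f(U_{b'})+G\le\ell\theta+G$ for every $b$. Therefore
\[
  G\ge\frac1\ell-\ell\theta=\theta+\tau>0 .
\]
In particular, a pair with positive marginal value exists, and the search does
not fail.

Let $\mu$ be the ratio chosen in the final insertion. Its minimality gives
$a(O)\ge\mu G$. Marginal values only decrease during the search, so all earlier
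ratios are at most $\mu$. The returned block has value below $\theta+\tau$,
because its last item is thin. Thus
$a(S_C)\le\mu(\theta+\tau)\le\mu G\le a(O)$.
\end{proof}

We now use this search as an approximate separation routine for the system dual
to \eqref{eq:P}.

\begin{lemma}\label{lem:lp}
In deterministic polynomial time, one can either find a set $\calC$ of valid
columns together with a solution of \eqref{eq:P}, or correctly conclude that
the scaled optimum is below $1$.
\end{lemma}

\begin{proof}
By Farkas' lemma, \eqref{eq:P} is infeasible over $\calC$ exactly when there are
real numbers $u_i$ and numbers $\pi_j,\lambda\ge0$ such that
\begin{equation}
\begin{aligned}
  \textstyle\sum_iu_i&\ge1+\textstyle\sum_j\pi_j+\lambda B,\\
  u_i&\le\pi_j+\lambda c_{ij}&&\text{for fat }j\in\Gamma_i,\\
  u_i&\le\pi(S_C)+\lambda c_C&&\text{for }C\in\calC_i .
\end{aligned}
\label{eq:dual}
\end{equation}
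Run the ellipsoid method on this system. At a query point, first check the sign
constraints and the first two lines. If they hold, run
Algorithm~\ref{alg:column} for each player $i$ with prices
$a_j=\pi_j+\lambda c_{ij}$. If a returned column violates the third line, add it
to $\calC$ and use its inequality as the cut.

Suppose that no violation is found at some query point, and that a feasible
allocation $(O_i)$ gives every player value at least $1$. Then
\[
  u_i\le\sum_{j\in O_i}(\pi_j+\lambda c_{ij})\qquad\text{for every }i.
\]
This follows from the second line of \eqref{eq:dual} if $O_i$ contains a fat
item, and from Lemma~\ref{lem:column} otherwise. Summing over the players
contradicts the first line. We may therefore stop and report that the optimum is
below $1$.

Otherwise every query is answered by a cut of polynomial encoding length. After
polynomially many queries, the ellipsoid method establishes that the explicit
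inequalities and the generated cuts have no common solution~\cite{GLS}. Then
\eqref{eq:P} is feasible over the generated columns, and we solve it as an
explicit LP.
\end{proof}

\subsection{Deterministic splitting oracle}

Fix a finite set $\calC$ of columns. A \emph{state of level $k$} is a
non-negative integer vector $X$, indexed like $(x,z)$, such that
\[
  \sum_jX_{ij}+\sum_{C\in\calC_i}X_C=2^k\quad\text{for every player }i,
  \qquad
  \sum_iX_{ij}\le2^k\quad\text{for every fat }j.
\]
It represents the fractional solution $X/2^k$. Its \emph{overlap} is
\[
  L(X)=\max_{C:\,X_C>0}\ \sum_{D\in\calC}X_D\,\kappa(C,D),
\]
with $L(X)=0$ if no column is used. We call the state \emph{certified} if
\begin{equation}
  L(X)\le\bigl(4+2^{k/3}\bigr)^3 .
  \label{eq:certificate}
\end{equation}
The right-hand side is close to $2^k$ for large $k$ and equals $125$ for $k=0$.

\subsubsection{Balanced signs}

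The next lemma is a deterministic version of Harvey's discrepancy
bound~\cite{Harvey}, weakened to a form that is convenient to iterate. We follow
his method: divide each row into classes of entries of similar magnitude, and
apply the local lemma to the classes.

\begin{lemma}\label{lem:signs}
Let $R\ge125$ be rational and put $s=R^{1/3}$. Let $A$ be a rational matrix with
entries in $[-1,1]$, whose rows have $\ell_1$-norm at most $R$ and whose columns
have $\ell_1$-norm at most $2R$. In deterministic polynomial time, one can find
a vector $\chi$ of signs such that
\[
  \|A\chi\|_\infty\le3s^2+3s+1 .
\]
\end{lemma}

\begin{proof}
Let $q$ be the number of columns of $A$. Round every entry toward zero to a
multiple of $1/q$. This preserves the hypotheses and changes each coordinate of
$A\chi$ by at most $1$. It suffices to achieve $3s^2+3s$ for the rounded matrix.

\emph{The events.}
For a row $r$ and an integer $h\ge0$, let
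\[
  V_{rh}=\{v:4^{-h-1}<|A_{rv}|\le4^{-h}\},\qquad
  \sigma_{rh}=\sum_{v\in V_{rh}}|A_{rv}| .
\]
We consider only nonempty classes. They satisfy
\begin{equation}
  \sum_h\sigma_{rh}\le R,\qquad
  |V_{rh}|\le4^{h+1}\sigma_{rh},\qquad
  \sum_{v\in V_{rh}}A_{rv}^2\le4^{-h}\sigma_{rh}.
  \label{eq:classes}
\end{equation}
Define
\[
  \Lambda_{rh}=\ln(128R^2)+h\ln8+\frac{|V_{rh}|}{4R},\qquad
  t_{rh}=\sqrt{2\cdot4^{-h}\sigma_{rh}\bigl(\tfrac54\Lambda_{rh}+\ln2\bigr)},
\]
and choose a rational number $t'_{rh}\in[t_{rh},1.01\,t_{rh}]$. For independent
uniform signs $\chi_v$, let $E_{rh}$ be the event
$\bigl|\sum_{v\in V_{rh}}A_{rv}\chi_v\bigr|>t'_{rh}$. Hoeffding's inequality and
\eqref{eq:classes} give
\begin{equation}
  \Pr[E_{rh}]\le2\exp\Bigl(-\frac{t_{rh}^2}{2\cdot4^{-h}\sigma_{rh}}\Bigr)
  =e^{-5\Lambda_{rh}/4}.
  \label{eq:hoeffding}
\end{equation}

\emph{The local-lemma condition.}
Set $\xi(E_{rh})=8^{-h}/(128R^2)$. By the column bound, an index $v$ belongs to
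at most $8R\,4^h$ classes with a given value of $h$. The sum of $\xi$ over all
events involving $\chi_v$ is therefore at most
\[
  \sum_{h\ge0}\frac{8R\,4^h\,8^{-h}}{128R^2}=\frac1{8R}.
\]
Since $1-y\ge e^{-2y}$ for $0\le y\le1/2$,
\[
  \xi(E_{rh})\prod_{E'\sim E_{rh}}(1-\xi(E'))
  \ge\xi(E_{rh})\,e^{-|V_{rh}|/(4R)}=e^{-\Lambda_{rh}} .
\]
Together with \eqref{eq:hoeffding}, this verifies the inequality required by
Theorem~\ref{thm:lll}. There are at most $q$ events per row. Every partial
signed sum is a multiple of $1/q$ in $[-q,q]$, so dynamic programming computes
the conditional probabilities exactly in polynomial time. We thus obtain signs
that avoid all the events.

\emph{Summing the classes.}
Use $\sum_h4^{-h}=4/3$, $\sum_hh4^{-h}=4/9$, and \eqref{eq:classes} to obtain
\[
  \sum_h4^{-h}\Lambda_{rh}
  \le\tfrac43\ln(128R^2)+\tfrac49\ln8+1\le8.4+8\ln s .
\]
Hence $\sum_h4^{-h}(\frac54\Lambda_{rh}+\ln2)\le11.5+10\ln s$. The
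Cauchy--Schwarz inequality and $\ln s\le s/e$ now give
\[
  \Bigl(\sum_ht'_{rh}\Bigr)^2
  \le1.01^2\,s^3(23+20\ln s)
  \le s^3(23.5+7.6s).
\]
For $s\ge5$, the last expression is at most $s^3(9s+18)\le(3s^2+3s)^2$. Finally,
$|(A\chi)_r|\le\sum_ht'_{rh}$ because no event occurs.
\end{proof}

\subsubsection{Trails and mixing}

Let $X$ be a state of level $k\ge1$. Form a bipartite graph with the players on
one side and the fat items and columns on the other. Join $i$ to $j$ if $X_{ij}$
is odd, and join a column $C$ to its player if $X_C$ is odd. Every player has
even degree, and every column has degree at most one.

At each vertex, pair the incident edges, leaving one unpaired if the degree is
odd. Following these pairs partitions the edges into trails. No open trail ends
at a player, so every trail, open or closed, has even length. Label the edges of
a trail $P$ alternately by $+1$ and $-1$. Let $d^P$ be the vector of these
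labels, indexed like $X$ and equal to zero outside $P$. The construction has two
properties:
\begin{enumerate}
\item[(a)] Edges paired at a vertex lie on the same trail and have opposite
labels.
\item[(b)] Columns occur only at the ends of trails. A trail therefore contains
at most two columns, and if it contains two, their labels are opposite.
\end{enumerate}

\begin{algorithm}[ht]
\KwIn{A certified state $X$ of level $k\ge1$.}
\KwOut{Two states of level $k-1$.}
Construct the trails $P$ and the vectors $d^P$\;
$A_{CP}\gets\sum_{D\in\calC}d^P_D\,\kappa(C,D)$ for every trail $P$ and every $C$
with $X_C>0$\;
Find $\chi$ by Lemma~\ref{lem:signs} with $R=\max\{L(X),125\}$\;
$d\gets\sum_P\chi_Pd^P$\;
\Return{$X^+=(X+d)/2$ and $X^-=(X-d)/2$}\;
\caption{$\operatorname{Split}(X)$}\label{alg:split}
\end{algorithm}

The trails preserve the assignment constraints for every choice of signs. The
symmetry of $\kappa$ allows us to choose signs that also preserve the
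certificate.

\begin{theorem}\label{thm:split}
Algorithm~\ref{alg:split} returns two certified states of level $k-1$ with
$X^++X^-=X$. Thus $X/2^k$ is the uniform mixture of $X^+/2^{k-1}$ and
$X^-/2^{k-1}$.
\end{theorem}

\begin{proof}
The vector $d$ is $\pm1$ on the odd coordinates of $X$ and zero elsewhere. Hence
$X^+$ and $X^-$ are non-negative integer vectors whose supports lie in that of
$X$. By (a), the entries of $d$ at each player sum to zero. At a fat item $j$,
they sum to zero if $\sum_iX_{ij}$ is even, and to $\pm1$ otherwise. In the
latter case $\sum_iX_{ij}\le2^k-1$. It follows that both outputs are states of
level $k-1$.

We next check the hypotheses of Lemma~\ref{lem:signs}. Property (b) and
$0\le\kappa\le1$ imply $|A_{CP}|\le1$. Every column with an odd coordinate lies
on exactly one trail, so
\[
  \sum_P|A_{CP}|\le\sum_{D:\,X_D\text{ odd}}\kappa(C,D)
  \le\sum_DX_D\,\kappa(C,D)\le R .
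\]
If $D$ lies on a trail, then $X_D>0$. By symmetry and integrality,
\[
  \sum_{C:\,X_C>0}\kappa(C,D)\le\sum_CX_C\,\kappa(D,C)\le R .
\]
Property (b) now gives $\sum_C|A_{CP}|\le2R$ for every trail $P$.

Put $s=R^{1/3}$. Since $X$ is certified, $s\le4+2^{k/3}$. For every $C$ with
$X_C>0$,
\[
  \sum_DX^\pm_D\,\kappa(C,D)
  =\frac12\Bigl(\sum_DX_D\,\kappa(C,D)\pm(A\chi)_C\Bigr)
  \le\frac{s^3+3s^2+3s+1}{2}=\frac{(s+1)^3}{2}.
\]
Finally,
\[
  \frac{(s+1)^3}{2}
  \le\bigl(5\cdot2^{-1/3}+2^{(k-1)/3}\bigr)^3
  \le\bigl(4+2^{(k-1)/3}\bigr)^3,
\]
because $125/2<64$. Both outputs are therefore certified.
\end{proof}

\subsection{Recursive rounding}

The rounding procedure follows the cheaper outcome of each split. It applies to
any division into fat and thin items and to arbitrary columns, valid or not.

\begin{algorithm}[ht]
\KwIn{Columns $\calC$ and a solution $(x,z)$ of \eqref{eq:P}.}
\KwOut{A feasible allocation.}
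Construct a certified state $X$ of level $K$ by Lemma~\ref{lem:initial}\;
\For{$k=K,K-1,\ldots,1$}{
  $(X^+,X^-)\gets\operatorname{Split}(X)$\;
  Replace $X$ by the cheaper of $X^+$ and $X^-$\;
}
Give each fat item $j$ with $X_{ij}=1$ to player $i$\;
Divide the thin items among the columns with $X_C=1$ by Lemma~\ref{lem:share}\;
\caption{$\operatorname{Round}(\calC,x,z)$}\label{alg:round}
\end{algorithm}

\begin{theorem}\label{thm:round}
Algorithm~\ref{alg:round} returns an allocation of cost at most $\cost(x,z)$.
Each player $i$ receives either one fat item of $\Gamma_i$ or a subset
$S\subseteq S_C$ of a column $C\in\calC_i$ with
\begin{equation}
  \omega_C(S)\ge\frac{\omega_C(S_C)}{249}-\max_{j\in S_C}\omega_C(j).
  \label{eq:share}
\end{equation}
\end{theorem}

We first construct the initial state. This is the only place where the
thin-item constraints of \eqref{eq:P} are used.

\begin{lemma}\label{lem:initial}
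Let $K$ be the least non-negative integer with $2^K\ge|\calC|^2$. A certified
state $X$ of level $K$ with $\cost(X)\le2^K\cost(x,z)$ can be found in
polynomial time.
\end{lemma}

\begin{proof}
Consider the real vectors that satisfy the player and fat-item constraints of
level $K$ and lie coordinatewise between the floor and the ceiling of
$2^K(x,z)$. They form a bipartite flow polytope with integer data, which
contains $2^K(x,z)$. A vertex $X$ of minimum cost is integral and satisfies the
cost bound. For every thin item $j$, we have
$\sum_{D:j\in S_D}X_D\le2^K+|\calC|$. Thus every column $C$ satisfies
\[
  \sum_DX_D\,\kappa(C,D)
  \le\sum_jw_C(j)\sum_{D:\,j\in S_D}X_D
  \le2^K+|\calC|\le\bigl(4+2^{K/3}\bigr)^3,
\]
where the last step uses $|\calC|\le2^{2K/3}$.
\end{proof}

It remains to separate the selected columns. Each item ranks them by its
normalized weight in them, and the overlap bounds the average rank of a column.
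Shares that decrease with the rank give a fractional assignment, which we round
by the slot construction of Shmoys and Tardos~\cite{ST}.

\begin{lemma}\label{lem:share}
Let $\mathcal S$ be a set of columns with
$\sum_{D\in\mathcal S}\kappa(C,D)\le125$ for all $C\in\mathcal S$. In polynomial
time, one can choose pairwise disjoint subsets of the sets $S_C$,
$C\in\mathcal S$, each satisfying \eqref{eq:share}.
\end{lemma}

\begin{proof}
For each item $j$, list the columns of $\mathcal S$ containing it in
non-increasing order of $w_C(j)$. Let $r_j(C)\ge1$ be the position of $C$. Each
of the first $r_j(C)$ columns $D$ has $\min\{w_C(j),w_D(j)\}=w_C(j)$. Hence
\[
  \sum_{j\in S_C}w_C(j)\,r_j(C)\le\sum_{D\in\mathcal S}\kappa(C,D)\le125 .
\]
Give $C$ the fraction
\[
  y_{Cj}=\frac{\max\{0,\,250-r_j(C)\}}{249\cdot125}
\]
of item $j\in S_C$. Since $\sum_{r=1}^{249}(250-r)=249\cdot125$, the fractions
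of any item sum to at most one. Moreover,
\[
  \sum_{j\in S_C}w_C(j)\,y_{Cj}\ge\frac{250-125}{249\cdot125}=\frac1{249}.
\]

For each $C$, order its items by non-increasing weight. Cut their masses
$y_{Cj}$ into consecutive slots of mass one, possibly followed by one incomplete
slot. The masses define a fractional matching that covers all complete slots of
all columns and uses each item at most once. By integrality of bipartite
matching, we can match every complete slot to a distinct item that has positive
mass in it.

The item matched to a slot is at least as heavy as every item in the next slot.
Its weight therefore covers the fractional weight of that next slot. Only the
fractional weight of the first slot is left uncovered, and this is at most
$\max_jw_C(j)$. Thus $C$ receives normalized weight at least
$1/249-\max_jw_C(j)$. Multiplying by $\omega_C(S_C)$ gives \eqref{eq:share}.
\end{proof}

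\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Theorem~\ref{thm:split}, all states in the loop are certified, and each
iteration at least halves the cost. Lemma~\ref{lem:initial} therefore implies
that the final state has cost at most $\cost(x,z)$. This state has level zero.
It assigns exactly one fat item or one column to each player and uses each fat
item at most once. By \eqref{eq:certificate}, its overlap is at most $125$, so
Lemma~\ref{lem:share} applies. Passing to subsets of the selected columns cannot
increase the cost, since all $c_{ij}$ are non-negative.
\end{proof}

\section{Analysis and implementation}\label{sec:analysis}

\subsection{Approximation guarantee}

We locate a guess close to the optimum and apply Theorem~\ref{thm:round} to the
LP solution found for that guess.

\begin{proof}[Proof of the guarantee in Theorem~\ref{thm:main}]
Every candidate is feasible by Theorem~\ref{thm:round}. Assume $\OPT>0$, since
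otherwise any candidate suffices. Take an optimal allocation and replace each
bundle by its most valuable subset. This preserves feasibility and optimality.
Let $O_i$ be a bundle of value $\OPT$, and let $j\in O_i$ maximize $p_j$. Then
$p_j\le\OPT\le mp_j$ by the choice of $O_i$ and \eqref{eq:upper}. Consequently,
$\mathcal T$ contains a guess with $\OPT/1.003\le T\le\OPT$.

For this guess, Lemma~\ref{lem:lp} produces a solution of \eqref{eq:P} over
valid columns. Consider the rounded allocation in scaled units. A player who
receives a fat item has value at least $\tau$, by \eqref{eq:restricted}. Any
other player $i$ receives a subset $S$ of a valid column $C$. Validity,
\eqref{eq:share}, and \eqref{eq:identities} give
\[
  f_i(S)\ge\omega_C(S)\ge\frac\theta{249}-\tau=\tau .
\]
Every unscaled value is thus at least $T/\alpha\ge\OPT/(1.003\,\alpha)$. The
claim follows from $1.003\cdot997<1000$ and $1.003\cdot2990<3000$.
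\end{proof}

Theorem~\ref{thm:round} also has two structural consequences. The first gives a
constant factor for the non-uniform hypergraph matching problem underlying
\cite{BGR}.

\begin{corollary}
Suppose that every player has $d\ge1$ candidate sets, each containing at least
$498$ items, and that every item lies in at most $d$ candidate sets in total.
Then the players can receive disjoint sets, each containing at least a $1/498$
fraction of one of that player's candidates.
\end{corollary}

\begin{proof}
Declare all items thin, and use unit weights, zero costs, and $z_C=1/d$.
Equation~\eqref{eq:share} gives $|S|\ge|S_C|/249-1\ge|S_C|/498$.
\end{proof}

The second concerns the \emph{configuration LP} at value $T$. It assigns to each
player $i$ a distribution over subsets of $\Gamma_i$ of value at least $T$, with
each item used at most once in expectation and with expected total cost at most
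$B$. A valuation is \emph{XOS} if it is a maximum of non-negative additive
functions.

\begin{corollary}
For XOS valuations satisfying \eqref{eq:restricted}, feasibility of the
configuration LP at value $T>0$ implies $\OPT\ge T/498$.
\end{corollary}

\begin{proof}
Call $j$ fat if $p_j\ge T/498$. Replace each configuration containing a fat item
by one such item. Turn each remaining configuration into a column, using an
additive function that attains its value and discarding items of weight zero.
This yields a solution of \eqref{eq:P}. Every column has total weight at least
$T$, its weights bound the valuation from below, and each weight is less than
$T/498$. Theorem~\ref{thm:round} gives each player value at least $T/498$.
\end{proof}

\subsection{Oracle complexity and implementation}

There are $O(m\log(2m))$ guesses. A column search makes at most $m$ insertions
and uses $O(m^2)$ value queries. For each guess, the ellipsoid method performs
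polynomially many searches, so $|\calC|$ is polynomial in the input length.

Rounding makes no value queries. It solves one flow problem, calls
$\operatorname{Split}$ exactly $K=O(\log(2+|\calC|))$ times, and computes one
bipartite matching. Each split has at most $nm+|\calC|$ trails and at most
$|\calC|$ matrix rows, so Lemma~\ref{lem:signs} runs in polynomial time. Every
step is deterministic, which completes the proof of Theorem~\ref{thm:main}.

Theorem~\ref{thm:lll} is needed only for determinism. The resampling algorithm
of Moser and Tardos~\cite{MT} can be applied to the same events instead. It gives
the same guarantees on every run, in expected polynomial time.

\section{Conclusion}\label{sec:conclusion}

The restricted Santa Claus problem admits a deterministic constant-factor
approximation with submodular valuations and a hard budget. This removes the
$O(\log\log N)$ factor of~\cite{BGR} and the $O(\log N)$ factor of~\cite{RRW}.
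The proof repeatedly expresses a solution as a mixture of two coarser ones. The
mixture accounts for the cost, while a symmetric overlap bound holds for each
outcome and accounts for the thin items.

We have not optimized the constants, and a wide gap to the hardness factor $2$
remains. The argument also needs the players to agree on which items are fat,
because Lemma~\ref{lem:share} may lose one item per player. The integrality gap
in~\cite{BS} shows that rounding the configuration LP cannot give a constant
factor without an assumption of this kind. It would be interesting to find a
local search that maintains the overlap bound with a small constant.

\begin{thebibliography}{99}\small

\bibitem{AKS} C.~Annamalai, C.~Kalaitzis, and O.~Svensson. Combinatorial
algorithm for restricted max-min fair allocation. \emph{ACM Trans. Algorithms},
13(3), 2017.

\bibitem{AFS} A.~Asadpour, U.~Feige, and A.~Saberi. Santa Claus meets hypergraph
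matchings. \emph{ACM Trans. Algorithms}, 8(3), 2012.

\bibitem{BGR} \'E.~Bamas, P.~Garg, and L.~Rohwedder. The submodular Santa Claus
problem in the restricted assignment case. In \emph{ICALP}, 2021.

\bibitem{BMR} \'E.~Bamas, S.~Morell, and L.~Rohwedder. The submodular Santa
Claus problem. In \emph{SODA}, 2025.

\bibitem{BS} N.~Bansal and M.~Sviridenko. The Santa Claus problem. In
\emph{STOC}, 2006.

\bibitem{BD} I.~Bez\'akov\'a and V.~Dani. Allocating indivisible goods.
\emph{ACM SIGecom Exchanges}, 5(3), 2005.

\bibitem{CGH} K.~Chandrasekaran, N.~Goyal, and B.~Haeupler. Deterministic
algorithms for the Lov\'asz local lemma. \emph{SIAM J. Comput.}, 42(6), 2013.

\bibitem{CKMV} C.~Chekuri, P.~Kulkarni, R.~Mehta, and J.~Vondr\'ak. Cycle
cancellation for submodular fractional allocations and applications.
arXiv:2511.21099, 2025.

\bibitem{CLSZ} S.~Chen, K.~Lin, X.~Sun, and J.~Zhang. A deterministic
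$0.401$-approximation for non-monotone submodular maximization under matroid
constraints. arXiv:2610.16785, 2026.

\bibitem{CFHLZ} Y.~Chen, Y.~Feng, W.~Hu, S.~Li, and R.~Zhang. Santa Claus and
weighted Nash social welfare with subadditive valuations. arXiv:2611.05229, 2026.

\bibitem{CM} S.-W.~Cheng and Y.~Mao. Restricted max-min allocation:
approximation and integrality gap. In \emph{ICALP}, 2019.

\bibitem{DRZ} S.~Davies, T.~Rothvoss, and Y.~Zhang. A tale of Santa Claus,
hypergraphs and matroids. In \emph{SODA}, 2020.

\bibitem{Feige} U.~Feige. On allocations that maximize fairness. In \emph{SODA},
2008.

\bibitem{Gabow} H.~N.~Gabow. Using Euler partitions to edge color bipartite
multigraphs. \emph{Int. J. Comput. Inf. Sci.}, 5(4), 1976.

\bibitem{GHIM} M.~X.~Goemans, N.~J.~A.~Harvey, S.~Iwata, and V.~Mirrokni.
Approximating submodular functions everywhere. In \emph{SODA}, 2009.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric
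Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HSS} B.~Haeupler, B.~Saha, and A.~Srinivasan. New constructive aspects
of the Lov\'asz local lemma. \emph{J. ACM}, 58(6), 2011.

\bibitem{HCCW} K.~Han, Z.~Cao, S.~Cui, and B.~Wu. Deterministic approximation
for submodular maximization over a matroid in nearly linear time. In
\emph{NeurIPS}, 2020.

\bibitem{Harvey} N.~J.~A.~Harvey. A note on the discrepancy of matrices with
bounded row and column sums. \emph{Discrete Math.}, 338(4), 2015.

\bibitem{LSV} L.~Lov\'asz, J.~Spencer, and K.~Vesztergombi. Discrepancy of
set-systems and matrices. \emph{European J. Combin.}, 7(2), 1986.

\bibitem{MT} R.~A.~Moser and G.~Tardos. A constructive proof of the general
Lov\'asz local lemma. \emph{J. ACM}, 57(2), 2010.

\bibitem{RRW} L.~Rohwedder, A.~Rouhani, and L.~Wennmann. Cost preserving
dependent rounding for allocation problems. In \emph{ICALP}, 2025.

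\bibitem{ST} D.~B.~Shmoys and \'E.~Tardos. An approximation algorithm for the
generalized assignment problem. \emph{Math. Programming}, 62, 1993.

\end{thebibliography}
\end{document}
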